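\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{The Gopakumar--Vafa invariants of threefold flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y\to X$ be a flopping contraction of a smooth complex threefold. We determine which collections of integers occur as the Gopakumar--Vafa invariants of $Y$, by a criterion on the associated root system. For an irreducible flopping curve the answer is a short list, with a single entry in each of the lengths $4$, $5$ and $6$. We also show that the invariants of such a curve determine the topological type of $X$. As a corollary, the contraction algebra of a flop of length $4$, $5$ or $6$ has dimension $60$, $125$ or $200$ respectively.
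\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The realisation problem}
Let $(X,0)$ be a germ of a normal Gorenstein complex threefold. By a \emph{flop} we mean a projective morphism $\pi:Y\to X$ such that $Y$ is smooth, $\pi$ is an isomorphism over $X\setminus\{0\}$, and $C=\pi^{-1}(0)$ is a curve. The flop is \emph{simple} if $C$ is irreducible. Its \emph{length} $\ell$ is then the multiplicity of the scheme-theoretic fibre along $C$, and $1\le\ell\le6$.

Under a general small deformation of $Y$, the curve $C$ breaks up into disjoint smooth rational curves with normal bundle $\cO(-1)^{\oplus2}$. The number of these in an effective class $\beta\in H_2(Y,\Z)$ is the \emph{Gopakumar--Vafa (GV) invariant} $n_\beta$ \cite{BKL,Kat}. For a simple flop we put $n_k=n_{k[C]}$, which is nonzero exactly for $1\le k\le\ell$. These numbers determine the contribution of $C$ to Gromov--Witten theory.

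\begin{prob}\label{prob}
Which collections $(n_\beta)$ are the GV invariants of a flop? In particular, which tuples $(n_1,\dots,n_\ell)$ come from simple flops?
\end{prob}

In length one, Reid's pagodas \cite{Rei} realise every positive integer. Brown and Wemyss \cite{BW25} settled length two by classifying noncommutative potentials of type $D$, and discovered that some pairs never occur. They have also begun the study of potentials of type $E$. In higher length, Donovan and Wemyss \cite{DW25} proved lower bounds for the $n_k$. Examples in every length were computed by Karmazyn \cite{Kar}, and by Collinucci, De Marco, Sangiovanni and Valandro \cite{CDSV} using Higgs fields. For reducible $C$, Nabijou and Wemyss \cite{NW} identified the classes with $n_\beta\ne0$, and Zhang \cite{Zha} found constraints in type $cA_n$ together with the full answer for $cA_2$. We know of no earlier complete answer in any length $\ell\ge3$, or for reducible curves in general.

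\subsection{Translation to Lie theory}
We solve Problem~\ref{prob} with an idea from the theory of irregular connections. Kamgarpour and Sage \cite{KS} estimate the adjoint irregularity of a formal flat $G$-bundle as follows. They diagonalise over a ramified cover, observe that Galois descent makes the leading coefficient an eigenvector of a Weyl group element, and add up pole orders one root at a time. The minimum is reached in the Coxeter case. We will see that a flop has a similar expansion, that its GV invariants are sums of the same kind, and that smoothness of $Y$ puts us in the Coxeter case.

\subsubsection{The type of a flop}
Let $\Phi$ be an irreducible simply laced root system with simple roots $S$, Cartan subalgebra $\fh$ and Weyl group $W$. A proper subset $J\subset S$ determines a subsystem $\Phi_J$ and a subgroup $W_J$. Write $\Phi_1,\dots,\Phi_s$ for the irreducible components of $\Phi_J$ and $h_1,\dots,h_s$ for their Coxeter numbers.

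Contracting the curves indexed by $J$ in the minimal resolution of the Du Val singularity of type $\Phi$ gives a surface which deforms over $\fh/W_J$. A flop has \emph{type} $(\Phi,J)$ if it is the pullback of this family along an \emph{arc}, that is, a holomorphic germ $(\C,0)\to(\fh/W_J,0)$. Every flop has at least one type; see \S\ref{ss:families}. A choice of type identifies $H_2(Y,\Z)$ with $\Z\Phi/\Z\Phi_J$, and we write $\bar\alpha$ for the class of a root $\alpha$.

\subsubsection{Admissible functions}
Fix a Coxeter element $w$ of $W_J$, and for $\nu\in\Q$ set
\[
E_\nu=\{v\in\fh\mid wv=e^{2\pi i\nu}v\}.
\]

\begin{defe}
A function $r:\Phi\to\Q_{>0}$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $r(\alpha)=1/h_i$ for all $\alpha\in\Phi_i$ and all $i$;
\item[(A2)] for every $\alpha\in\Phi$ there is $v\in E_{r(\alpha)}$ such that $\alpha(v)\neq0$, while $\gamma(v)=0$ for all roots $\gamma$ with $r(\gamma)>r(\alpha)$.
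\end{enumerate}
\end{defe}

Condition (A2) is the criterion of Goresky, Kottwitz and MacPherson \cite{GKM} for a root valuation stratum to be nonempty. It depends only on how $r$ orders the roots and on the values of $r$ modulo $1$, which must lie in $\frac1{|w|}\Z/\Z$. For a given type, a finite computation in linear algebra therefore lists all admissible functions, in finitely many families.

\subsubsection{A criterion for realisability}
Here is our first main result.

\begin{thm}\label{t:main}
A collection $(n_\beta)$ is the collection of GV invariants of a flop of type $(\Phi,J)$ if and only if there is an admissible function $r$ with
\begin{equation}\label{eq:gv}
n_\beta=\sum_{\alpha\in\Phi,\ \bar\alpha=\beta}r(\alpha)\qquad\text{for all effective }\beta\ne0.
\end{equation}
Moreover, $r_{\min}(\alpha)=\min\{\nu>0\mid\alpha|_{E_\nu}\ne0\}$ is the smallest admissible function. It gives lower bounds for all the $n_\beta$, and a single flop attains all of them.
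\end{thm}

\begin{exam}
If $J=\emptyset$, then $n_\alpha=r(\alpha)$. Admissibility says that $r$ is integer valued and that each set $\{\alpha\mid r(\alpha)\ge\nu\}$ is the intersection of $\Phi$ with a subspace. In type $A$, this means that the minimum of $n_\alpha,n_\gamma,n_{\alpha+\gamma}$ is attained at least twice whenever $\alpha,\gamma,\alpha+\gamma$ are positive roots. In type $D_4$ these conditions no longer suffice: take the value $2$ on four orthogonal pairs $\pm\alpha$ and the value $1$ elsewhere.
\end{exam}

\subsection{Simple flops}
For irreducible curves the criterion can be solved in closed form.

\begin{thm}\label{t:simple}
The GV invariants of simple flops are exactly the following tuples.
\[
\begin{array}{c|ll}
\ell&(n_1,\dots,n_\ell)&\\ \hline
1&(m)&m\ge1\\
2&(2m+3,m),\quad(2j+2,m)&1\le j\le m\\
3&(6,3,1),\quad(7,m,1)&m\ge4\\
4&(6,5,2,1)&\\
5&(8,6,4,2,1)&\\
6&(6,6,4,3,2,1)&
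\end{array}
\]
\end{thm}

The first two rows recover the results of Reid and of Brown--Wemyss mentioned above. The other four are the new part. The GV invariants do not determine a flop analytically \cite{BW18}, but they do determine its topology. Recall that $X$ is a hypersurface germ in $\C^4$.

\begin{thm}\label{t:top}
Let $Y\to X$ and $Y'\to X'$ be simple flops with the same GV invariants. Then $X$ and $X'$ belong to a connected family of hypersurface singularities with constant Milnor number, each of which is the base of a simple flop with these invariants. In particular, the germs $(\C^4,X)$ and $(\C^4,X')$ are homeomorphic. Flops of length at least $4$ give exactly three topological types, with Milnor numbers $27$, $41$ and $43$.
\end{thm}

The same computation shows that a curve of large length cannot sweep out an exceptional divisor.

\begin{thm}\label{t:div}
Let $Y\to X$ be a projective crepant resolution of a compound Du Val germ $(X,0)$, not assumed isolated. If the fibre over $0$ is an irreducible curve of multiplicity at least $4$, then $Y\to X$ is a flop.
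\end{thm}

This fails in multiplicity $3$; see Remark~\ref{r:div}.

\subsection{Contraction algebras and multiple classes}
Consider a simple flop of a smooth quasi-projective threefold, and let $A_{\mathrm{con}}$ be its contraction algebra \cite{DW16}. Toda \cite{Tod} proved that $\dim A_{\mathrm{con}}=\sum_kk^2n_k$. Theorem~\ref{t:simple} therefore gives the following.

\begin{cor}
In length $3$, the dimension of $A_{\mathrm{con}}$ is $27$ or a multiple of $4$ which is at least $32$. In lengths $4$, $5$ and $6$ it is $60$, $125$ and $200$ respectively.
\end{cor}

The table also governs arbitrary flops, one ray at a time. A reduction of this kind appears in \cite{NW}.

\begin{cor}
Let $\beta$ be a primitive effective class on any flop. The sequence $(n_\beta,n_{2\beta},\dots)$ is either zero or one of the tuples of Theorem~\ref{t:simple} followed by zeros. In particular, $n_{k\beta}\le4$ for all $k\ge3$.
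\end{cor}

\begin{proof}
Choose a type $(\Phi,J)$ and a function $r$ as in Theorem~\ref{t:main}, and suppose that the sequence is nonzero. The roots whose class lies in $\Z\beta$ form a Levi subsystem of rank $|J|+1$. Its simple roots are $J\cup\{\gamma\}$ for some positive root $\gamma$. They span a saturated sublattice of $\Z\Phi$, so $\bar\gamma=\beta$.

Let $\Psi$ be the irreducible component containing $\gamma$. For $k\ge1$, the roots of class $k\beta$ are the roots of $\Psi$ in which $\gamma$ has coefficient $k$. Each $\Phi_i$ is contained in $\Psi$ or orthogonal to it. Projecting the vectors in (A2) to the span of the coroots of $\Psi$ shows that $r|_\Psi$ is admissible for $(\Psi,J\cap\Psi)$. By Theorem~\ref{t:main}, the sequence consists of the GV invariants of a flop of this type, and such a flop is simple.
\end{proof}

\subsection{Further directions}
We do not classify flops up to analytic isomorphism. That would require a description of the arcs with given $r$ which yield isomorphic threefolds. We also leave open the converse of Theorem~\ref{t:top}, namely whether the topological type of $X$ determines the GV invariants. Finally, Brown and Wemyss \cite{BW25} conjecture that finite-dimensional Jacobi algebras of potentials in noncommuting variables are contraction algebras. Theorem~\ref{t:simple} provides a strong numerical test of this conjecture.

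\subsection{Organization and notation}
In \S\ref{s:arcs} we recall how flops are described by arcs, and express the GV invariants and the Milnor number as sums over roots. In \S\ref{s:smooth} we find the arcs for which $Y$ is smooth. The root count behind Theorem~\ref{t:simple} is carried out in \S\ref{s:key}, and the main theorems are deduced in \S\ref{s:proofs}.

We have an orthogonal decomposition $\fh=\fz\oplus\fh_1\oplus\dots\oplus\fh_s$, where $\fz=\fh^{W_J}$ and $\fh_i$ is spanned by the coroots of $\Phi_i$. The Weyl group of $\Phi_i$ is $W_i$. All power series and Puiseux series are convergent. The valuation $\val$ is normalised by $\val t=1$, with $\val0=\infty$. We put $\zeta_p=e^{2\pi i/p}$.

\section{Puiseux expansions of arcs}\label{s:arcs}

\subsection{The standard families}\label{ss:families}
The following description is due to Brieskorn, Tyurina, Pinkham and Reid; see \cite{Pin,Rei} and the account in \cite{KM}.

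\begin{thm}\label{t:families}
Let $\Phi$ have rank $m$ and Coxeter number $h$.
\begin{enumerate}
\item The semiuniversal deformation $\cX\to\fh/W$ of the Du Val singularity $F_0(\xi)=0$ of type $\Phi$ is given by
\[
F_0(\xi)+u_1g_1(\xi)+\dots+u_{m-1}g_{m-1}(\xi)+u_m=0,\qquad\xi\in\C^3.
\]
Here the $g_j$ are nonconstant monomials, and the $u_j$ are homogeneous generators of $\C[\fh]^W$ of degrees $d_1\le\dots\le d_{m-1}<d_m=h$. The singular fibres lie exactly over the zeros of $\prod_{\alpha\in\Phi}\alpha$.
\item The pullback of $\cX$ to $\fh/W_J$ has a simultaneous crepant partial resolution $\cY_J$. Its central fibre $Y_0$ is obtained from the minimal resolution by contracting the curves indexed by $J$, and has one singular point $p_i$ for each $\Phi_i$. Near $p_i$, the family $\cY_J$ is the pullback of the family \textup{(1)} for $\Phi_i$ along the projection $\fh/W_J\to\fh_i/W_i$.
\item The base of a flop is a compound Du Val germ. Every projective crepant resolution of a singular compound Du Val germ is the pullback of some $\cY_J\to\cX$ along an arc $(\C,0)\to(\fh/W_J,0)$. The parameter $t$ of the arc may be taken to define a general hyperplane section.
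\end{enumerate}
\end{thm}

The components of $C$ correspond to the nodes of $S\setminus J$. Since $t$ vanishes at $0\in X$, the scheme-theoretic fibre over $0$ can be computed in $Y_0$. The multiplicity of a component is therefore its coefficient in the fundamental cycle, that is, in the highest root.

\begin{thm}[Katz--Morrison \cite{KM}]\label{t:KM}
For a simple flop of length $\ell=1,\dots,6$, the general hyperplane section has type $A_1,D_4,E_6,E_7,E_8,E_8$ respectively. The set $S\setminus J$ consists of the unique node whose coefficient in the highest root is $\ell$.
\end{thm}

\subsection{Lifting an arc}
Since $\fh\to\fh/W_J$ is finite, every arc lifts to a Puiseux series
\[
x(t)=\sum_{\nu>0}x_\nu t^\nu,\qquad x_\nu\in\fh.
\]
The lift is unique up to $W_J$. Continuing $x$ once around $t=0$ produces another lift, so there is $\sigma\in W_J$ with
\begin{equation}\label{eq:descent}
\sigma x_\nu=e^{2\pi i\nu}x_\nu\qquad\text{for all }\nu.
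\end{equation}
Conversely, a series satisfying \eqref{eq:descent} for some $\sigma\in W_J$ descends to an arc. We write $Y_x\to X_x$ for the corresponding pullback, and put
\[
r_x(\alpha)=\val\alpha(x(t))\in\Q_{>0}\cup\{\infty\}.
\]

\begin{lem}\label{l:small}
Suppose that $Y_x$ is smooth. Then $Y_x\to X_x$ is a flop if and only if $r_x$ takes only finite values.
\end{lem}

\begin{proof}
By Theorem~\ref{t:families}(1), $r_x$ is finite if and only if the fibres of $X_x$ over small $t\ne0$ are smooth. In that case $Y_x\to X_x$ is an isomorphism over $t\ne0$, so it contracts only the exceptional curve of $Y_0$. Also $X_x$ is a hypersurface with an isolated singularity, hence normal and Gorenstein. Conversely, for a flop $X_x\setminus\{0\}$ is smooth, so the fibres over small $t\ne0$ are smooth by the Bertini--Sard theorem.
\end{proof}

\subsection{Two sums over roots}
Both formulas below are consequences of known results.

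\begin{prop}\label{p:counts}
If $Y_x\to X_x$ is a flop, then
\[
n_\beta=\sum_{\bar\alpha=\beta}r_x(\alpha)\qquad\text{and}\qquad\mu(X_x)=\sum_{\alpha\in\Phi}r_x(\alpha)-\rank\Phi,
\]
where $\mu$ denotes the Milnor number.
\end{prop}

\begin{proof}
Let $D_\beta\subset\fh/W_J$ be the image of the hyperplanes $\ker\alpha$ with $\bar\alpha=\beta$. Over a general point of $D_\beta$, the morphism from $\cY_J$ contracts one $(-2)$-curve, of class $\beta$. Bryan, Katz and Leung \cite{BKL} show, by making the arc transverse to these divisors, that $n_\beta$ is the local intersection number of the arc with $D_\beta$; see \cite{NW} for reducible $C$. The polynomial $\prod_{\bar\alpha=\beta}\alpha$ is $W_J$-invariant. It is a reduced equation of $D_\beta$, because its factors are pairwise nonproportional and $\fh\to\fh/W_J$ is \'etale at a general point of each of their zero sets. Its order along the arc is the first sum.

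Let $F(\xi,t)$ be the equation of $X_x$ given by Theorem~\ref{t:families}(1). The section $t=0$ has Milnor number $\rank\Phi$, so the L\^e--Greuel formula \cite[Ch.~5]{Loo} reads
\[
\mu(X_x)+\rank\Phi=\dim\cO_{\C^4,0}/(F,\partial_{\xi_1}F,\partial_{\xi_2}F,\partial_{\xi_3}F).
\]
As a module over the base, the structure sheaf of the critical locus of $\cX\to\fh/W$ is the cokernel of a square matrix whose determinant is a reduced equation of the discriminant \cite[Chs.~4 and~6]{Loo}. After pulling back along the arc, the right-hand side is therefore $\val\prod_{\alpha\in\Phi}\alpha(x(t))$.
\end{proof}

\section{Arcs with smooth total space}\label{s:smooth}

Let $\cA$ be the vector space of Puiseux series $x=\sum_{\nu>0}x_\nu t^\nu$ with $x_\nu\in E_\nu$ for all $\nu$. These are the series satisfying \eqref{eq:descent} for our fixed Coxeter element $w$. The aim of this section is the following result.

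\begin{prop}\label{p:smooth}
The pullback of $\cY_J$ along an arc is smooth if and only if the arc has a lift $x\in\cA$ such that $r_x$ satisfies \textup{(A1)}.
\end{prop}

\subsection{The leading term}
We use a theorem of Kostant \cite[\S9]{Kos}; see also \cite{Spr}. If an element of an irreducible Weyl group has an eigenvector with eigenvalue $\zeta_h$, then it is a Coxeter element, and no root vanishes on the eigenvector. Conversely, a Coxeter element has the eigenvalue $\zeta_h$, and all its eigenvalues are $h$-th roots of unity different from $1$.

\begin{lem}\label{l:leading}
Let $x$ be a lift of an arc in $\fh/W$, and let $\sigma\in W$ satisfy \eqref{eq:descent}. The pullback of $\cX$ along the arc is smooth at the origin if and only if the leading exponent of $x$ is $1/h$. In that case $\sigma$ is a Coxeter element, and $r_x(\alpha)=1/h$ for every $\alpha\in\Phi$.
\end{lem}

\begin{proof}
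Each $u_j(x(t))$ lies in $t\C\{t\}$. The only linear term in the equation of the pullback therefore comes from $u_m$, and smoothness means that $\val u_m(x(t))=1$. This fails if $x=0$. Otherwise, let $vt^\nu$ be the leading term of $x$. Then
\[
u_j(x(t))=u_j(v)t^{d_j\nu}+\text{higher order terms}.
\]
As $v\ne0$, some $u_j(v)$ is nonzero. For any such $j$ the number $d_j\nu$ is a positive integer, so $\nu\ge1/h$.

If $\val u_m(x(t))=1$, then $h\nu\le1$, and hence $\nu=1/h$. Conversely, if $\nu=1/h$, then $d_j\nu$ is an integer only for $j=m$. Thus $u_m(v)\ne0$ and $\val u_m(x(t))=1$. Finally, in this case $\sigma v=\zeta_hv$ by \eqref{eq:descent}, and Kostant's theorem gives the last assertion.
\end{proof}

\begin{rem}
The use of invariant polynomials to constrain the leading term follows \cite[\S4]{KS}. In the smooth case we get $\sum_\alpha r_x(\alpha)=|\Phi|/h=\rank\Phi$. This is the counterpart of the equality between adjoint irregularity and rank which, by \cite{KS}, characterises Frenkel--Gross connections.
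\end{rem}

\subsection{Proof of Proposition~\ref{p:smooth}}
Choose a lift $x$ and an element $\sigma\in W_J$ satisfying \eqref{eq:descent}. The threefold $Y_x$ is smooth at every smooth point of its Cartier divisor $Y_0$. By Theorem~\ref{t:families}(2) and Lemma~\ref{l:leading}, it is smooth at $p_i$ if and only if the $\fh_i$-component of $x$ has leading exponent $1/h_i$. Condition (A1) implies this, since $\Phi_i$ spans $\fh_i^*$.

Conversely, suppose that $Y_x$ is smooth. Lemma~\ref{l:leading} shows that $r_x$ satisfies (A1), and that the component of $\sigma$ in each $W_i$ is a Coxeter element. Hence $g\sigma g^{-1}=w$ for some $g\in W_J$, and $gx$ is the required lift.\qed

\subsection{Prescribing the valuations}
For $r:\Phi\to\Q_{>0}$, let $\cA_r=\{x\in\cA\mid r_x=r\}$. The next lemma is essentially in \cite{GKM}; we include the short proof.

\begin{lem}\label{l:strata}
The set $\cA_r$ is nonempty if and only if $r$ satisfies \textup{(A2)}. If $x,x'\in\cA_r$, then $(1-z)x+zx'\in\cA_r$ for all but finitely many $z\in\C$.
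\end{lem}

\begin{proof}
The series $x\in\cA$ with $r_x\ge r$ form a vector space $V_r$. Inside it, $\cA_r$ is the locus where none of the finitely many linear forms $\lambda_\alpha(x)=\alpha(x_{r(\alpha)})$ vanishes. This proves the second statement.

If $x\in\cA_r$, then $v=x_{r(\alpha)}$ has the property required in (A2). Conversely, if $v$ is as in (A2), then $vt^{r(\alpha)}$ lies in $V_r$, and $\lambda_\alpha$ is nonzero on it. A complex vector space is not a finite union of hyperplanes, so $\cA_r$ is nonempty.
\end{proof}

\section{A key result about marked diagrams}\label{s:key}

In this section $S\setminus J=\{\alpha_0\}$. The \emph{level} of a root is its $\alpha_0$-coefficient, and $\ell$ is the level of the highest root. We call $x\in\cA$ \emph{smooth} if $r_x$ satisfies (A1). The \emph{level sums} of $x$ are the numbers $\sum r_x(\alpha)$, taken over the roots of level $k$, for $k=1,\dots,\ell$.

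\subsection{Statement of the result}

\begin{prop}\label{p:key}
\leavevmode
\begin{enumerate}
\item Suppose that $\ell\le3$ and that $(\Phi,J)$ is as in Theorem~\ref{t:KM}. The level sums of the smooth $x$ with finite $r_x$ are exactly the tuples in row $\ell$ of Theorem~\ref{t:simple}. They determine $r_x$ up to the centraliser of $w$ in $W_J$.
\item Suppose that $\ell\ge4$. For smooth $x$, the function $r_x$ is finite and independent of $x$. Its level sums form the tuple in row $\ell$ of Theorem~\ref{t:simple}.
\end{enumerate}
\end{prop}

We begin by listing the roots of each level. Let $y$ be the restriction of $\alpha_0$ to the line $\fz$. A root of level $k\ge1$ can be written as
\[
\alpha=\omega_1+\dots+\omega_s+ky,\qquad\omega_i=\alpha|_{\fh_i}.
\]
Since $\alpha\notin\Phi_J$, it pairs with every coroot of $\Phi_J$ to $0$ or $\pm1$. Thus each $\omega_i$ is zero or minuscule. Such weights form exactly one $W_i$-orbit in each coset of the root lattice of $\Phi_i$ \cite[VIII, \S7.3]{Bou}. The coset of $\omega_i$ is $k$ times that of $\alpha_0|_{\fh_i}$, and $\alpha_0|_{\fh_i}$ is minus the fundamental weight of the node joined to $\alpha_0$. The roots of level $k$ form a $W_J$-stable set, which is nonempty for $1\le k\le\ell$. Hence this set is the full product of the corresponding orbits.

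If $\Phi_i$ has type $A_{p-1}$, we use coordinates $a_1,\dots,a_p$ with sum zero. The orbits are
\[
O_j=\Big\{\sum_{q\in I}a_q\ \Big|\ |I|=j\Big\},\qquad0\le j<p.
\]
We may negate all the coordinates if necessary. The orbit at level $k$ is then $O_k$ if $\alpha_0$ is joined to an end node, and $O_{2k}$ if it is joined to the node next to an end, with indices read modulo $p$. Number the coordinates so that $w$ shifts them cyclically. The $\fh_i$-component of a smooth $x$ then has the form
\begin{equation}\label{eq:typeA}
a_q(t)=a(\zeta_p^qt^{1/p}),\qquad a'(0)\ne0,
\end{equation}
where $a(u)\in\C\{u\}$ has no terms of degree divisible by $p$. The $\fz$-component of $x$ is a series $y(t)\in t\C\{t\}$. Conversely, such series can be chosen freely and independently for the different factors.

\subsection{Proof for lengths at most three}
If $\ell=1$, the only positive root is $y$, and its valuation is an arbitrary positive integer.

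Let $\ell=2$, so that $\Phi=D_4$ and $\Phi_J=3A_1$. The three factors give odd series $a,b,c$ in $u=t^{1/2}$ with nonzero linear terms. The roots are
\[
\pm a\pm b\pm c+y\quad\text{(level 1)},\qquad2y\quad\text{(level 2)}.
\]
So the second level sum is $m=\val y$. Up to overall sign there are four series $a\pm b\pm c$, and any two of them have sum or difference equal to one of $\pm2a,\pm2b,\pm2c$. Hence at most one of the four has zero linear term. After changing signs by $W_J$, which is abelian, we may assume that the three other than $a+b+c$ have nonzero linear terms. They account for six roots of valuation $1/2$.

Put $e=\ord_u(a+b+c)$, which is odd or infinite. Since $y$ is even in $u$, the two remaining roots of level $1$ have valuation $\frac12\min(e,2m)$. The first level sum is therefore
\[
3+\min(e,2m).
\]
This is $2m+3$ if $e>2m$, and $2j+2$ if $e=2j-1$ with $1\le j\le m$. Every such pair occurs: take $a=b=u$, $c=-2u+u^e$ and $y=t^m$. In each case the level sums determine all the valuations.

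Let $\ell=3$, so that $\Phi=E_6$ and $\Phi_J=2A_2+A_1$. Write $a_q$ and $b_q$ for the coordinates \eqref{eq:typeA} on the two factors $A_2$, and $\pm c$ for those on $A_1$. Then $\val c=1/2$. The roots of levels $1$, $2$ and $3$ are respectively
\[
a_p+b_q\pm c+y,\qquad-a_p-b_q+2y,\qquad\pm c+3y\qquad(p,q\in\Z/3).
\]
The third level sum is always $1$. The coefficient of $t^{1/3}$ in $a_p+b_q$ is $a'(0)\zeta_3^p+b'(0)\zeta_3^q$. If $a'(0)^3+b'(0)^3\ne0$, then all $18+9$ roots of levels $1$ and $2$ have valuation $1/3$, and we get $(6,3,1)$.

Otherwise, shift the $b_q$ cyclically so that $a'(0)+b'(0)=0$; this is the action of an element centralising $w$. The roots with $p\ne q$ still have valuation $1/3$. For $p=q$ we have $\val(a_p+b_p)\ge2/3$, so the six roots $a_p+b_p\pm c+y$ have valuation exactly $1/2$. The three roots $-a_p-b_p+2y$ have valuation $e/3$, where
\[
e=\ord_u\big(a(u)+b(u)-2y(u^3)\big)\ge2.
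\]
The level sums are thus
\[
\big(\tfrac{12}3+\tfrac62,\ \tfrac63+e,\ 1\big)=(7,e+2,1),
\]
and again they determine the valuations. Every $e\ge2$ occurs with $a=u$: take $(b,y)=(-u+u^e,0)$ if $3\nmid e$, and $(b,y)=(-u,t^{e/3})$ if $3\mid e$. This proves (1).\qed

\begin{rem}\label{r:div}
For $\ell=3$, the choice $a=u$, $b=-u$, $y=0$ gives $e=\infty$. The threefold $Y_x$ is smooth, but $Y_x\to X_x$ is not a flop.
\end{rem}

\subsection{Proof for lengths at least four}
There are five marked diagrams with $\ell\ge4$. The table below gives $\Phi_J$ and the sizes of the orbits at each level, with $1$ standing for the zero weight. In $A_6$, and in the factor $A_4$ of $A_4+A_3$, the root $\alpha_0$ is joined to the node next to an end. In $D_5$ it is joined to a spin node. In all other factors it is joined to an end node.
\[
\begin{array}{c|c|cccccc}
\Phi&\Phi_J&1&2&3&4&5&6\\ \hline
E_7&A_3+A_2+A_1&4{\cdot}3{\cdot}2&6{\cdot}3{\cdot}1&4{\cdot}1{\cdot}2&1{\cdot}3{\cdot}1&&\\
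E_8&A_6+A_1&21{\cdot}2&35{\cdot}1&7{\cdot}2&7{\cdot}1&&\\
E_8&D_5+A_2&16{\cdot}3&10{\cdot}3&16{\cdot}1&1{\cdot}3&&\\
E_8&A_4+A_3&10{\cdot}4&5{\cdot}6&5{\cdot}4&10{\cdot}1&1{\cdot}4&\\
E_8&A_4+A_2+A_1&5{\cdot}3{\cdot}2&10{\cdot}3{\cdot}1&10{\cdot}1{\cdot}2&5{\cdot}3{\cdot}1&1{\cdot}3{\cdot}2&5{\cdot}1{\cdot}1
\end{array}
\]

Let $x$ be smooth. We claim that every nonzero $\omega_i$ has valuation exactly $1/h_i$ along $x$, apart from two weights of $A_3$ and two weights of $D_5$, whose valuations are at least $1/2$.

In type $A_{p-1}$, the coefficient of $t^{1/p}$ in $\sum_{q\in I}a_q$ is $a'(0)\sum_{q\in I}\zeta_p^q$. For $p$ prime and $I$ nonempty and proper, this is nonzero. For $p=4$ it vanishes only for $I=\{1,3\}$ and $I=\{2,4\}$. In type $D_5$, where the Coxeter number is $8$, choose orthonormal coordinates on which $w$ acts by
\[
z_1\mapsto z_2\mapsto z_3\mapsto z_4\mapsto-z_1,\qquad z_5\mapsto-z_5.
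\]
Along $x$, the leading term of $z_q$ for $q\le4$ is $\kappa\zeta_8^qt^{1/8}$ with a common $\kappa\ne0$, while $z_5\in t^{1/2}\C\{t\}$. The numbers $\zeta_8,\dots,\zeta_8^4$ are linearly independent over $\Q$. So the half-spin weights $\frac12\sum\pm z_q$ have valuation $1/8$, as do all the vector weights except $\pm z_5$. This proves the claim.

In each row of the table the numbers $h_i$ are distinct, every root of positive level has some $\omega_i\ne0$, and $\val y\ge1$. The exceptional weights occur only at level $2$, where they are accompanied by a nonzero weight of valuation $1/3$ or $1/5$. Hence exactly one summand of $\alpha=\sum\omega_i+ky$ has least valuation, and no cancellation is possible. Thus $r_x(\alpha)$ is finite and independent of $x$. The level sums are as follows, where $\frac Nd$ records $N$ roots of valuation $\frac1d$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l}
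A_3+A_2+A_1&\big(\frac{24}4,\ \frac{12}4+\frac63,\ \frac84,\ \frac33\big)=(6,5,2,1)\\
A_6+A_1&\big(\frac{42}7,\ \frac{35}7,\ \frac{14}7,\ \frac77\big)=(6,5,2,1)\\
D_5+A_2&\big(\frac{48}8,\ \frac{24}8+\frac63,\ \frac{16}8,\ \frac33\big)=(6,5,2,1)\\
A_4+A_3&\big(\frac{40}5,\ \frac{30}5,\ \frac{20}5,\ \frac{10}5,\ \frac44\big)=(8,6,4,2,1)\\
A_4+A_2+A_1&\big(\frac{30}5,\ \frac{30}5,\ \frac{20}5,\ \frac{15}5,\ \frac63,\ \frac55\big)=(6,6,4,3,2,1)
\end{array}
\]
This proves (2).\qed

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:main}}
By Proposition~\ref{p:smooth} and Lemma~\ref{l:small}, the flops of type $(\Phi,J)$ are the morphisms $Y_x\to X_x$ with $x\in\cA$ for which $r_x$ is finite and satisfies (A1). By Lemma~\ref{l:strata}, the functions $r_x$ which arise are exactly the admissible ones. Proposition~\ref{p:counts} now gives \eqref{eq:gv}.

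Every admissible $r$ satisfies $r\ge r_{\min}$, by (A2). If $r_{\min}(\gamma)>\nu$, then $\gamma$ vanishes on all of $E_\nu$, so $r_{\min}$ satisfies (A2). Finally, $E_\nu\cap\fh_i$ is zero for $0<\nu<1/h_i$, and for $\nu=1/h_i$ it contains a vector on which no root of $\Phi_i$ vanishes. Hence $r_{\min}$ satisfies (A1).\qed

\subsection{Proof of Theorem~\ref{t:simple}}
A simple flop of length $\ell$ has the type given by Theorem~\ref{t:KM}. Conversely, flops of this type exist by Theorem~\ref{t:main}, and they are all simple of length $\ell$. They correspond to the smooth $x$ with finite $r_x$, and their GV invariants are the level sums of $x$. The result follows from Proposition~\ref{p:key}.\qed

\subsection{Proof of Theorem~\ref{t:top}}
The two flops have the same length, so by Theorem~\ref{t:KM} they have a common type. Represent them by smooth series $x,x'\in\cA$. Applying an element of $W_J$ which centralises $w$ does not change the arc and preserves $\cA$. By Proposition~\ref{p:key}, we may therefore assume that $r_x=r_{x'}=r$.

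By Lemma~\ref{l:strata}, the series $x^{(z)}=(1-z)x+zx'$ lies in $\cA_r$ for all $z$ in the complement of a finite subset of $\C$. This complement is connected and contains $0$ and $1$. The equation of $X_{x^{(z)}}$ depends holomorphically on $z$. Each member of this family is the base of a simple flop with the given GV invariants. By Proposition~\ref{p:counts} and (A1), its Milnor number is
\[
|J|+2\sum_kn_k-\rank\Phi=2\sum_kn_k-1,
\]
independently of $z$. L\^e and Ramanujam \cite{LR} proved that a family of isolated hypersurface singularities of dimension different from $2$, with constant Milnor number, has constant embedded topological type. This applies here, since the dimension is $3$.

For $\ell=4,5,6$ the formula gives $\mu=27,41,43$. The Milnor number is an invariant of the embedded topological type, so these three types are distinct.\qed

\subsection{Proof of Theorem~\ref{t:div}}
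By Theorem~\ref{t:families}(3) and Proposition~\ref{p:smooth}, the resolution is $Y_x\to X_x$ for a smooth $x\in\cA$ attached to a marked diagram with $\ell\ge4$. Proposition~\ref{p:key}(2) shows that $r_x$ is finite, so Lemma~\ref{l:small} applies.\qed

\end{document}
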